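\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Gradient blow-up profiles in any dimension]{Classification of gradient blow-up profiles for the diffusive Hamilton--Jacobi equation in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gradient blow-up for $u_t-\Delta u=|\nabla u|^p$, $p>2$, in a smooth bounded domain of $\R^N$ with zero Dirichlet data. For every solution and at every blow-up point, we prove that $u_\nu^{2-p}$ is, to leading order, a nonzero nonnegative polynomial in time and the tangential variables, parabolically homogeneous of even degree. No symmetry, monotonicity or convexity is assumed. Conversely, every positive polynomial of this kind occurs, at any given boundary point of any domain. In particular, the tangential profile is not universal. We also show that the quantization of blow-up rates known in dimension one fails for $N\ge2$: the gradient can grow like $(T-t)^{-q/(p-2)}$ with $q$ having any prescribed rational fractional part.
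\end{abstract}

\maketitle

\section{Introduction}

We describe the singularities of the problem
\begin{equation}\label{main}
\begin{cases}
u_t-\Delta u=|\nabla u|^p&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0&\text{in }\Omega.
\end{cases}
\end{equation}
Here $\Omega\subset\R^N$ is a bounded $C^\infty$ domain, $N\ge2$, $p>2$, and $u_0\in C^1(\overline\Omega)$ vanishes on $\partial\Omega$. A solution means the maximal classical solution, and $T$ is its existence time. If $T<\infty$, then $u$ stays bounded while $\|\nabla u(t)\|_\infty\to\infty$. We call $x_0$ a \emph{blow-up point} if $\nabla u$ is unbounded near $(x_0,T)$. Such points lie on $\partial\Omega$ \cite{SZ}.

In one dimension the phenomenon is well understood. After the works \cite{GH,PS20}, Mizoguchi and Souplet \cite{MS} classified all singularities, using zero-number arguments. The gradient grows like $(T-t)^{-n/(p-2)}$ for an integer $n\ge1$, and every $n$ occurs. For nonradial solutions in higher dimensions, sharp rates and tangential profiles have been obtained under additional hypotheses. Attouchi and Souplet \cite{AS} proved the rate with $n=1$ for time-increasing solutions, in convex domains if $p<3$ and in balls or annuli if $p\le3$. Single-point blow-up was constructed in planar domains in \cite{LS,Es}. Porretta and Souplet \cite{PS17} found the tangential profile $|x-x_0|^{-2/(p-2)}$ for $N=2$ and $p\le3$, on a flat boundary and under a monotonicity condition.

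For arbitrary solutions, the closest result is due to Filippucci, Pucci and Souplet \cite{FPS}. To recall it, let $d_\Omega$ be the distance to $\partial\Omega$, let $\nu$ be the inward normal, and put
\[
\beta=\frac1{p-1},\qquad\alpha=1-\beta,\qquad U(s)=\frac{\beta^\beta}{\alpha}s^\alpha .
\]
Thus $U''=-(U')^p$, $(U')^{1-p}=(p-1)s$ and $(U')^{2-p}=(p-2)U$.

\begin{theoremA}[{\cite{SZ} and \cite[Theorems 1.1--1.4]{FPS}}]\leavevmode
\begin{enumerate}
\item[(i)] If $v\in C^2(\R^N_+)\cap C(\overline{\R^N_+})$ solves $-\Delta v=|\nabla v|^p$ and vanishes on $\{x_N=0\}$, then $v=0$ or $v=U(x_N+a)-U(a)$ with $a\ge0$.
\item[(ii)] If $u$ solves \eqref{main} and $T<\infty$, then $u\in C^{2,1}(\Omega\times(0,T])\cap C(\overline\Omega\times[0,T])$, $|\nabla u|\le Cd_\Omega^{-\beta}$, and $|u_t|\le C$ for $t\ge T/2$.
\item[(iii)] At a blow-up point $x_0$, $s^\beta\nabla u(x_0+s\nu(x_0),T)\to\beta^\beta\nu(x_0)$ as $s\to0^+$. Moreover, $|\nabla u|\to\infty$ and $\nabla u/|\nabla u|\to\nu(x_0)$ as $(x,t)\to(x_0,T)$.
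\end{enumerate}
\end{theoremA}

The normal profile is therefore universal. The behavior in time and along the boundary is left open in \cite[Remark 1.3(b)]{FPS}, where the authors suspect that several tangential profiles exist. We determine this behavior to leading order for all solutions.

Fix $x_0\in\partial\Omega$. For $x$ near $x_0$ let $\hat x$ be the nearest boundary point, and let $\xi\in\R^{N-1}$ be the projection of $\hat x-x_0$ on the tangent plane at $x_0$. We write
\[
y=d_\Omega(x),\qquad\tau=T-t,\qquad\rho=(|\xi|^2+y^2+\tau)^{1/2},\qquad m=\frac{u_\nu^{2-p}}{p-2}\quad\text{on }\partial\Omega\cap\{u_\nu>0\}.
\]
Degrees of polynomials are parabolic: $\xi_i$ and $y$ have degree one, and $\tau$ has degree two.

\begin{theorem}[Classification]\label{th:class}
Let $u$ solve \eqref{main} with $T<\infty$, and let $x_0$ be a blow-up point. There exist an integer $n\ge1$ and a nonzero polynomial $P(\xi,\tau)$, homogeneous of degree $2n$ and nonnegative for $\tau\ge0$, such that
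\begin{equation}\label{expansion}
m=P(\xi,\tau)+O(\rho^{2n+\gamma_0})\quad\text{on }\partial\Omega\times(0,T)\text{ as }\rho\to0,
\end{equation}
where $\gamma_0=\beta^2/24$.
\end{theorem}

The pair $(n,P)$ is clearly unique, and we call $P$ the \emph{profile} of $u$ at $x_0$. The corresponding expansion of $u$ inside $\Omega$ is given in Theorem \ref{th:dich}. Since $P(\cdot,1)\not\equiv0$, the one-dimensional rates hold along almost every parabola.

\begin{corollary}\label{co:parabola}
In Theorem \ref{th:class}, for all $\zeta\in\R^{N-1}$ outside the proper algebraic set $\{P(\cdot,1)=0\}$,
\[
u_\nu\big|_{\xi=\zeta\sqrt{T-t}}\sim\big((p-2)P(\zeta,1)\big)^{-\frac1{p-2}}(T-t)^{-\frac n{p-2}}\quad\text{as }t\to T.
\]
\end{corollary}

Our second result goes in the opposite direction. It also allows polynomials that are not homogeneous.

\begin{theorem}[Prescribed singularities]\label{th:exist}
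Let $x_0\in\partial\Omega$, let $\kappa\ge2$ be an integer, and let $\kappa\le\kappa'<(1+\beta/40)\kappa$. Let $g(\xi,\tau)$ be a polynomial such that, for some $c,C>0$,
\[
c\,(|\xi|^2+\tau)^{\kappa'/2}\le g\le C(|\xi|^2+\tau)^{\kappa/2}\quad\text{for small $|\xi|$ and small }\tau\ge0.
\]
Then, for every small $T>0$, there is a smooth $u_0\ge0$ whose solution has existence time $T$, blows up only at $x_0$, and satisfies
\begin{equation}\label{prescribed}
\nabla u=U'\big(y+U^{-1}(g)\big)\big(\nu(x_0)+o(1)\big)\quad\text{as }\rho\to0 .
\end{equation}
In particular, $m\sim g$.
\end{theorem}

\begin{corollary}\label{co:exist}
The following statements hold for every $\Omega$ and every $x_0\in\partial\Omega$.
\begin{enumerate}
\item[(i)] Every homogeneous polynomial $P$ of degree $2n\ge2$ that is positive on $\{\tau\ge0\}\setminus\{0\}$ is a profile at $x_0$. If $n>40(p-1)$, so is every nonzero homogeneous $P$ of degree $2n$ that is nonnegative for $\tau\ge0$.
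\item[(ii)] For every $n\ge1$ there is a solution with $u_\nu(x,T)\sim|x-x_0|^{-2n/(p-2)}$ as $x\to x_0$ on $\partial\Omega$.
\item[(iii)] For every $q_0\in\mathbb Q$ and all large $q\in q_0+\mathbb Z$ there is a solution with
\[
\|\nabla u(t)\|_\infty\sim(T-t)^{-q/(p-2)}\quad\text{as }t\to T.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
Part (ii) confirms the expectation of \cite{FPS}. Part (iii) shows that the quantization in \cite{MS} does not extend to $\|\nabla u(t)\|_\infty$ when $N\ge2$. What is quantized is the order of vanishing of $m$ in space-time. When $P$ has nontrivial zeros, the rate of $\|\nabla u(t)\|_\infty$ may depend on further terms of the expansion, and we do not determine the set of all such rates.
\end{remark}

The proofs start from the method used by Le \cite{Le} for singular elliptic equations. There, barriers made of a one-dimensional profile and the distance function fix the sharp constants, and rescaling to a half-space shows that the normalized gradient tends to the normal. For \eqref{main}, the rescaling step is Theorem A. We use the barrier step with a free shift in the profile, and we compare at every scale. This identifies $m$ with the trace of a solution of a linear Bessel equation, up to a smaller error. Barriers based on shifted profiles also appear in \cite{LS,PS17}. It follows that $m$ has a polynomial leading part or vanishes to infinite order. This alternative is familiar from the semilinear heat equation \cite{V}.

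The main difficulty is to exclude infinite order, since no zero number is available. We apply a Carleman estimate of the type in \cite{EF,KT} to $u_t$. The equation of $u_t$ has a boundary layer, which we can absorb only with a polynomial loss in the Carleman parameter. We therefore tie this parameter to a power of the scale. The resulting decay of $u_t(\cdot,T)$ at $x_0$ is fast enough to be propagated into $\Omega$. The construction in Theorem \ref{th:exist} uses a finite-dimensional topological argument, in the spirit of \cite{BK,MZ}.

Section \ref{s2} contains the barriers and the linear estimates. Section \ref{s3} proves the alternative, and Section \ref{s4} completes the proof of Theorem \ref{th:class}. Theorem \ref{th:exist} and Corollary \ref{co:exist} are proved in Section \ref{s5}.

\section{Estimates near the boundary}\label{s2}

We work near $x_0$ and identify $x$ with $(\xi,y)$. The symbols $|x|$ and $D$ refer to these coordinates, while $\nabla$ and $\Delta$ are the original operators. For $X=(x,t)$ and $X_1=(x_1,t_1)$ put
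\[
Q_\ell(X_1)=\{y>0,\ t\le t_1,\ |x-x_1|^2+t_1-t<\ell^2\},\qquad Q_r=\{y>0,\ \tau>0,\ \rho<r\}.
\]
We also set
\[
k=1+\beta,\qquad\sigma=\alpha\beta/4,\qquad\mathcal F[v]=v_t-\Delta v-|\nabla v|^p ,
\]
and fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

\subsection{The singular profile}
For a smooth function $d=y+O(y^2)$ and a constant $a\ge0$,
\begin{equation}\label{residual}
-\mathcal F[U(d+a)]=U'(d+a)^p\big(\mathcal R+(p-1)a\Delta d\big),\qquad
\mathcal R=|\nabla d|^p-|\nabla d|^2+(p-1)d\Delta d .
\end{equation}
Here $\mathcal R=O(y)$. Adding $c(\xi)y^{j+1}$ to $d$, with $j\ge1$, changes $\mathcal R$ by $(j+1)(p-2+(p-1)j)c\,y^j+O(y^{j+1})$. By induction and Borel's lemma, we can fix $d$ so that $\mathcal R$ vanishes to infinite order on $\{y=0\}$. The same device is used for the singular Yamabe problem \cite{ACF}. Define
\[
w=U(d)-u,\qquad b_0=k\,d^{-1}|\nabla d|^{p-2}\nabla d,\qquad L=\partial_t-\Delta-b_0\cdot\nabla .
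\]
Then $L$ is the linearization of $\mathcal F$ at $U(d)$. With $\dv_kZ=y^{-k}D\cdot(y^kZ)$, we have
\begin{equation}\label{L}
Lv=v_t-\dv_k(GDv)-B\cdot Dv,
\end{equation}
where $B$ and the symmetric matrix $G$ are smooth up to $y=0$, $G(0)=I$, and $Ge_N=e_N$. Put $L_0v=v_t-\dv_kDv$. Since $y\le\rho$,
\begin{equation}\label{LL0}
y^2|(L-L_0)v|\le C\rho\,\big(y|Dv|+y^2|D^2v|\big).
\end{equation}

\begin{lemma}\label{lem:int}
Let $M\ge1$. Suppose that $u$ solves the equation in $Q_{y/2}(X)$, with $|u|+y|\nabla u|\le C_0y^\alpha$ and $|w|\le\Sigma$ there, where $\Sigma\ge\rho(X)^M$. Then, at $X$,
\[
y|Dw|+y^2|D^2w|+y^2|w_t|\le C\min\{\Sigma,y^\alpha\},\qquad y^2|Lw|\le C\Sigma^{1+\beta/4}y^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Rescale the cylinder to unit size and divide $u$ by $y^\alpha$. Interior $L^q$ and Schauder estimates bound the rescaled $u$ in $C^{2+1/2,1+1/4}$. Hence $w$ solves a linear equation with bounded H\"older coefficients after rescaling, and with source $\mathcal F[U(d)]$, which vanishes to infinite order. This gives the first estimate. By Taylor's formula,
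\[
y^2|Lw|\le Cy^{-\alpha}(y|Dw|)^2+y^2|\mathcal F[U(d)]|\le Cy^{-\alpha}\min\{\Sigma,y^\alpha\}^2 ,
\]
and the second estimate follows.
\end{proof}

\subsection{Barriers}
For $\mu\in\R$ and $s\ge0$ let
\[
A(\mu)=U^{-1}(\mu^+),\qquad\Phi(s,\mu)=U(s+A(\mu))-\mu .
\]
For $\mu>0$, $\Phi(\cdot,\mu)$ is the one-dimensional steady state with $m=\mu$. Writing $a=A(\mu)$, we have, for $s>0$,
\begin{gather}
-\Phi_\mu=1-\big(a/(s+a)\big)^\beta\in[0,1],\label{Phimu}\\
0\le\Phi(s,\mu)-(U(s)-\mu)\le C\min\{a^\alpha,as^{-\beta}\}\le C|\mu|^{1+\beta/4}s^{-\sigma}.\label{tail}
\end{gather}
The next lemma recovers $m$ from the values of $u$ at a small height $H$.

\begin{lemma}[Comparison in the boundary layer]\label{lem:layer}
Given $M\ge1$, there is $c>0$ with the following property. Let $X_1=(\xi_1,0,t_1)$, and let $u$ be classical up to the time $t_1>0$. Let $0<\ell\le c$, $H>0$ and
\[
|\mu|\le\Sigma\le cH^\alpha,\qquad H^M\le\omega\le\Sigma,\qquad\Sigma H\le c\,\omega\ell .
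\]
Assume that $|w|\le\Sigma$ in $\mathcal D=Q_\ell(X_1)\cap\{d<H,\ t>0\}$, and that
\begin{equation}\label{top}
\Phi(d,\mu+\omega)-\omega d/H\le u\le\Phi(d,\mu-\omega)+\omega d/H\quad\text{on }\overline{\mathcal D}\cap(\{d=H\}\cup\{t=0\}).
\end{equation}
Then $|m(X_1)-\mu|\le5\omega$, and $|u-\Phi(d,\mu)|\le6\omega$ at the points $(\xi_1,y,t_1)$ with $d<H$.
\end{lemma}

On $\{d=H\}$, condition \eqref{top} holds as soon as $|u-\Phi(H,\mu)|\le\omega$.

\begin{proof}
Note that $H\le c\ell$. Put $\phi=(|x-x_1|^2+t_1-t)/\ell^2$ and
\[
V^\pm=\Phi(d,\mu\mp5\omega)\pm\psi,\qquad\psi=8\Sigma\phi-\omega d/H .
\]
The shift $a=A(\mu\mp5\omega)$ satisfies $a^\alpha\le C\Sigma$, so $a\le H$. Also $|\nabla\psi|\le C\omega/H\le U'(d+a)$ in $\mathcal D$. We expand $|\nabla V^\pm|^p$ and use \eqref{residual}. This gives
\begin{align*}
(d+a)\mathcal F[V^\pm]&=\mp k|\nabla d|^{p-2}\nabla d\cdot\nabla\psi+O\big(H|\psi_t-\Delta\psi|+H^\beta|\nabla\psi|^2+a^\alpha+H^M\big)\\
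&=\frac\omega H\Big[\pm k+O\Big(\frac{\Sigma H}{\omega\ell}+\frac\omega{H^\alpha}+H\Big)\Big].
\end{align*}
For small $c$, $V^+$ is thus a strict supersolution and $V^-$ is a strict subsolution.

On $\{\phi=1\}$ we have $V^-\le u\le V^+$, because $|\Phi(d,\mu\mp5\omega)-U(d)|\le6\Sigma$ by \eqref{Phimu}. For parameters not exceeding $6\Sigma$, the function $-\Phi_\mu$ is concave in $s$ and at least $1/2$ at $s=H$. So it is at least $s/(2H)$ on $(0,H]$. Hence \eqref{top} gives $V^-\le u\le V^+$ on $\{d=H\}\cup\{t=0\}$. On $\{y=0\}$ we have $V^+\ge0$, and $V^-\le0$ if $\mu+5\omega>0$. If $\mu+5\omega\le0$, then $V^-$ has infinite inward slope, so $V^--u$ has no maximum on $\{y=0,\ \phi<1\}$. In both cases $V^-\le u\le V^+$ in $\overline{\mathcal D}$. This proves the last assertion.

Since $u(X_1)=0$ and $u_\nu(X_1)$ is finite, we must have $\mu+5\omega>0$. Then $V^-$ touches $u$ at $X_1$, so $u_\nu(X_1)\ge U'(A(\mu+5\omega))$. That is, $0<m(X_1)\le\mu+5\omega$. If $\mu>5\omega$, then $V^+$ also touches $u$ at $X_1$, which gives $m(X_1)\ge\mu-5\omega$. If $\mu\le5\omega$, this inequality is trivial.
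\end{proof}

\subsection{The linear equation}
With respect to the measure $y'^k\,dx'$, the heat kernel of $L_0$ in the half-space is the classical Bessel kernel
\[
c_{N,k}\,t^{-\frac{N+k}2}\int_{-1}^1\exp\Big(-\frac{|\xi-\xi'|^2+y^2+y'^2-2syy'}{4t}\Big)(1-s^2)^{\frac k2-1}\,ds .
\]
It is even in $y$. Extended by zero to $t\le0$, it is smooth for $y,y'\ge0$ except at $x=x'$, $t=0$. Let $\mathcal Kf$ be the associated space-time potential of $f$. A polynomial $\Pi(\xi,y,\tau)$ is called \emph{caloric} if it is even in $y$ and $L_0\Pi=0$. It is then determined by its values on $\{y=0\}$, and also by its values at any one time. Part (iii) below is a standard argument, cf.\ \cite{CF}.

\begin{lemma}\label{lem:lin}
Consider functions on $\{y>0,\ \tau>0\}$, and let $f$ and $v$ vanish for $\rho>1$.
\begin{enumerate}
\item[(i)] If $|f|\le y^{-2-\sigma}$, then $|\mathcal Kf|\le Cy^{-\sigma}$. If $v\in W^{2,1}_{\infty,\rm loc}$ and $|v|+y|Dv|+y^2|L_0v|\le Cy^{-\sigma}$, then $v=\mathcal KL_0v$.
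\item[(ii)] If $|f|\le y^{-2-\sigma}$ and $f=0$ in $Q_{1/2}$, then $\mathcal Kf$ is smooth in $\overline{Q_{1/4}}$, with bounds on all derivatives independent of $f$. Its Taylor polynomials at $\rho=0$ are caloric.
\item[(iii)] Let $E>0$ not be an integer, and let $y^2|f|\le\rho^E(\rho/y)^\sigma$. There is a caloric polynomial $\Pi_f$ of degree less than $E$ such that
\[
|\mathcal Kf-\Pi_f|\le C_E\,\rho^E(\rho/y)^\sigma\quad\text{in }\{y>0,\ \tau>0\}.
\]
The map $f\mapsto\Pi_f$ is linear, and it is continuous under pointwise convergence within this class.
\end{enumerate}
\end{lemma}

\begin{proof}
In Green's formula on $\{y'>\eps\}$ the boundary terms are $O(\eps^{k-1-\sigma})$, which tends to zero. This gives $v=\mathcal KL_0v$. The same formula applies to $y^{-\sigma}$ on a finite time interval, with a positive initial term. Since $L_0y^{-\sigma}=\sigma(\beta-\sigma)y^{-2-\sigma}$, we obtain (i). Part (ii) follows by differentiating the kernel, because $y^{k-2-\sigma}$ is integrable near $y=0$.

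For (iii), let $r_j=2^{-j}$ and let $f_j$ be the part of $f$ in $\{r_j/2<\rho\le r_j\}$. Let $\Pi_j$ be the Taylor polynomial of $\mathcal Kf_j$ of degree $e=\lfloor E\rfloor$. By (i), (ii) and scaling, its coefficients of degree $i$ are $O(r_j^{E-i})$, and
\[
|\mathcal Kf_j-\Pi_j|\le
\begin{cases}
Cr_j^{E-e-1}\rho^{e+1}&\text{if }\rho<r_j/4,\\
Cr_j^{E+\sigma}y^{-\sigma}+Cr_j^{E-e}\rho^e&\text{if }\rho\ge r_j/4.
\end{cases}
\]
Set $\Pi_f=\sum_j\Pi_j$ and sum over $j$. Continuity follows from dominated convergence.
\end{proof}

\section{Asymptotics at a blow-up point}\label{s3}

In this section and the next, $x_0$ is a blow-up point of $u$, and $S(r)=\sup_{Q_r}|w|$. By Theorem A, Lemma \ref{lem:int} applies to $u$, and $0<m\to0$ as $\rho\to0$. Our goal here is the following alternative.

\begin{theorem}\label{th:dich}
One of the following holds.
\begin{enumerate}
\item[(a)] There is a nonzero homogeneous caloric polynomial $\Pi$ of degree $2n\ge2$ such that $u=\Phi(d,\Pi)+O(\rho^{2n+\gamma_0})$, and the conclusion of Theorem \ref{th:class} holds with $P=\Pi|_{y=0}$.
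\item[(b)] $S(r)=O(r^M)$ for every $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: $S(r)=o(r^\alpha)$.} The functions $u_r(x,t)=r^{-\alpha}u(rx,T+r^2t)$ satisfy $|u_r|+y|Du_r|\le Cy^\alpha$ and $|\partial_tu_r|\le Cr^{2-\alpha}$. Along subsequences they converge to stationary solutions in the half-space. The convergence is locally uniform up to the boundary and in $C^2$ in the interior. By Theorem A(i) and (iii), the only possible limit is $U(y)$.

\emph{Step 2: $S(r)=O(r^\kappa)$ for every $\kappa<1$.} Let $\Sigma_r=S(r)+r$ and $\chi=\vartheta(4\rho^2/r^2)$. By Lemma \ref{lem:int}, \eqref{LL0} and Step 1,
\[
y^2|L_0w|\le o(1)\,\Sigma_r(r/y)^\sigma\quad\text{in }Q_{r/2}\text{ as }r\to0 .
\]
Write $\chi w=\mathcal K(\chi L_0w)+v$, where $v=\mathcal K([L_0,\chi]w)$, and let $\mu$ be the value of $v$ at $\rho=0$. Lemma \ref{lem:lin}(i), (ii) gives $|\mu|\le C\Sigma_r$ and
\[
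|w-\mu|\le\Sigma_r\big(C\rho/r+o(1)(r/y)^\sigma\big)\quad\text{in }Q_{r/8}.
\]
Fix a small $\theta>0$, and let $r$ be small depending on $\theta$. By the last estimate and \eqref{tail}, Lemma \ref{lem:layer} applies at every boundary point with $\rho<\theta r$, with
\[
\ell=\theta r,\qquad H=\theta^2r,\qquad\Sigma=C\Sigma_r,\qquad\omega=C'\theta\Sigma_r,\qquad M=2 .
\]
Here $C$ and $C'$ do not depend on $\theta$. Since $m\to0$ as $\rho\to0$, we get $|\mu|\le5\omega$. Then $|w|\le C\theta\Sigma_r$ in $Q_{\theta r}$, by the lemma where $d<H$ and by the last estimate where $d\ge H$. Thus $\Sigma_{\theta r}\le C\theta\Sigma_r$. Choose $\theta$ with $C\theta\le\theta^\kappa$ and iterate.

\emph{Step 3: improvement of the exponent.} Suppose that $S(r)=O(r^\kappa)$ with $\kappa\ge1-\beta/2$, and write $\gamma=\gamma_0$. Then $\beta(\kappa-\alpha)/4\ge3\gamma$. Choose $E\in[\kappa+2\gamma,\kappa+3\gamma]$ not an integer. Lemma \ref{lem:int} and \eqref{LL0} give $y^2|L_0w|\le C\rho^E(\rho/y)^\sigma$. Apply Lemma \ref{lem:lin} to a fixed cutoff of $w$. We obtain a caloric polynomial $\Pi$ of degree less than $E$ such that
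\begin{equation}\label{outer}
|w-\Pi|\le C\rho^E(\rho/y)^\sigma\quad\text{for small }\rho .
\end{equation}
Then $|\Pi|\le C\rho^\kappa$ where $y\ge\rho/2$. So $\Pi$ is zero or homogeneous of a degree $j\in[\kappa,E)$.

At a boundary point $X_1$ with $\rho_1=\rho(X_1)$ small, use Lemma \ref{lem:layer} with
\begin{equation}\label{param}
\ell=\rho_1^{1+\gamma},\quad H=\rho_1^{1+2\gamma},\quad\mu=\Pi(X_1),\quad\Sigma=C\rho_1^\kappa,\quad\omega=C'\rho_1^{\kappa+\gamma},\quad M=2\kappa+1.
\end{equation}
Condition \eqref{top} follows from \eqref{outer}, from \eqref{tail}, and from the bound $C\rho_1^{\kappa-1}\ell$ on the oscillation of $\Pi$. Where $d\ge H$, we use \eqref{outer} and \eqref{tail} directly. The result is
\begin{equation}\label{inner}
|u-\Phi(d,\Pi)|\le C\rho^{\kappa+\gamma},\qquad|m-\Pi|\le C\rho^{\kappa+\gamma}\ \text{ on }\{y=0\}.
\end{equation}
In particular, $|w|\le|\Pi|+C\rho^{\kappa+\gamma}$ by \eqref{Phimu}.

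\emph{Step 4: conclusion.} Suppose that (b) fails. Let $\kappa^*<\infty$ be the supremum of the exponents $\kappa$ with $S(r)=O(r^\kappa)$. Apply Step 3 with $\kappa>\kappa^*-\gamma$. The bound $|w|\le|\Pi|+C\rho^{\kappa+\gamma}$ forces $\Pi\ne0$ and $j<\kappa+\gamma$. Hence $S(r)=O(r^j)$. Now apply Step 3 with $\kappa=j$. By \eqref{outer} it yields the same $\Pi$, and \eqref{inner} holds with $\kappa=j$.

The trace $P$ of $\Pi$ is nonzero. It is nonnegative for $\tau\ge0$ because $m>0$. A homogeneous polynomial of odd degree is odd in $\xi$, so $j$ is even. This is (a).
\end{proof}

\section{Exclusion of infinite order}\label{s4}

The function $z=u_t$ is bounded for $t\ge T/2$, vanishes on $\partial\Omega$ for $t<T$, and solves
\[
\mathcal Lz:=z_t-\Delta z-b\cdot\nabla z=0,\qquad b=p|\nabla u|^{p-2}\nabla u .
\]
By Theorem A, near $(x_0,T)$ we have
\begin{equation}\label{drift}
|b|\le C/y,\qquad b\cdot\nabla y\ge|b|/2 .
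\end{equation}

\subsection{Local estimates and a Carleman inequality}
The direction of the drift gives estimates that do not see the thickness of the boundary layer.

\begin{lemma}\label{lem:loc}
The following hold whenever the sets involved lie in a small fixed neighborhood of $(x_0,T)$.
\begin{enumerate}
\item[(i)] $z(X_1)^2\le C\ell^{-N-k-2}\int_{Q_\ell(X_1)}z^2y^k\,dx\,dt$.
\item[(ii)] If $K\ge1$, $0\le t_1-t_0\le\ell^2$ and $\mathcal O=\{y>0,\ |x-x_1|\le K\ell\}$, then
\[
|z(X_1)|\le\sup_{\mathcal O}|z(\cdot,t_0)|+Ce^{-K}\sup_{\mathcal O\times[t_0,t_1]}|z| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may take $t_1<T$, so that $b$ is bounded and the maximum principle applies.

(i) Let $0<\eta<1/4$ and $n_0=(N+k+2)/2$, and let $\phi$ be as in Lemma \ref{lem:layer}. By \eqref{drift},
\[
\psi=4\phi+C_1(\eta-y/\ell)+C_1(\eta^2-y^2/\ell^2)
\]
satisfies $\mathcal L\psi\ge0$ in $Q_\ell(X_1)$, for a large $C_1$ independent of $\eta$. If $y_1<\eta\ell$, comparison in $Q_{\ell/2}(X_1)\cap\{y<\eta\ell\}$ gives
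\[
|z(X_1)|\le\sup_{Q_{\ell/2}(X_1)\cap\{y=\eta\ell\}}|z|+2C_1\eta\sup_{Q_\ell(X_1)}|z| .
\]
Where $y\ge\eta\ell$, we use the interior $L^2$--$L^\infty$ estimate at scale $\eta\ell/2$. Hence, for every $X_1$,
\[
|z(X_1)|\le C_\eta\ell^{-n_0}\|y^{k/2}z\|_{L^2(Q_\ell(X_1))}+2C_1\eta\sup_{Q_\ell(X_1)}|z| .
\]
For $X\in Q_\ell(X_1)$ put $\ell_X=\ell(1-\sqrt{\phi(X)})$, and apply this inequality in $Q_{\ell_X/2}(X)$. Multiply by $\ell_X^{n_0}$ and take the supremum over $X$. The last term is absorbed if $2^{n_0+2}C_1\eta\le1$, and (i) follows.

(ii) Let $\zeta$ be smooth and nondecreasing, with $\zeta(s)=s$ on $[0,1]$ and $\zeta$ constant on $[2,\infty)$. Put
\[
F=(1+|x-x_1|^2/\ell^2)^{1/2}-4\zeta(y/\ell),\qquad\Psi=\exp\big(F+C_2(t-t_0)/\ell^2\big).
\]
By \eqref{drift}, $b\cdot\nabla F\le0$ for $y\le\ell$, and $|b\cdot\nabla F|\le C\ell^{-2}$ for $y\ge\ell$. So $\mathcal L\Psi\ge0$ for large $C_2$. Since $\Psi(X_1)\le C$ and $\Psi\ge e^K/C$ on $\{|x-x_1|=K\ell\}$, comparison gives (ii).
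\end{proof}

Next we pass to similarity variables. Replace $G$ in \eqref{L} by $I+\vartheta(|x|/r_0)(G-I)$, with $r_0$ small. On the whole half-space we then have
\[
|G-I|+|x||DG|\le C\min\{|x|,r_0\},\qquad|DG|+|x||D^2G|\le C .
\]
Put $\eps=\sqrt\tau=e^{-2s}$, $x=2\eps Y$ and $\langle Y\rangle=(1+|Y|^2)^{1/2}$. In these variables, integrals and norms are taken with respect to $Y_N^k\,dY\,ds$ on $\{Y_N>0,\ s>s_0\}$, and $\eps_0=e^{-2s_0}$. For $\lambda\ge N+k$ and $\eps_1>0$ let
\[
h(s)=\frac\lambda2\log\frac{\eps_1}\eps+\frac{K_0}4\lambda^{3/2}\eps,\qquad\Theta=e^{h(s)-|Y|^2/2}.
\]
Thus $h'\le\lambda$ and $h''=K_0\lambda^{3/2}\eps$. For $V=\Theta v$, a computation gives
\[
4\eps^2\Theta\,\big(v_t-\dv_k(GDv)\big)=\mathcal TV:=\mathcal AV+\mathcal SV ,
\]
where, with all derivatives taken in $Y$,
\begin{gather*}
\mathcal AV=V_s+Z\cdot DV+\tfrac12(\dv Z)V,\qquad\mathcal SV=-\dv_k(GDV)+(W-h'-N-k)V,\\
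Z=2(I-G)Y,\qquad W=2|Y|^2-GY\cdot Y .
\end{gather*}
Note that $Z_N=0$. Let $\mathcal V$ be the completion of $C_c^\infty(\R^N_+)$ for the form $\int(|DV|^2+|Y|^2V^2)Y_N^k\,dY$. Since $k>1$, Hardy's inequality bounds $V/Y_N$ in $L^2(Y_N^k\,dY)$ by $C\|V\|_{\mathcal V}$. For the same reason, $\mathcal V$ contains every bounded function for which the form is finite.

\begin{lemma}[Carleman inequality]\label{lem:carl}
One can fix $r_0,\eps_0$ small and $K_0$ large, independently of $\lambda$ and $\eps_1$, so that the following holds. If $V\in L^2(s_0,\infty;\mathcal V)$ vanishes for $s$ near $s_0$ and $\mathcal TV=F_1+F_2$, then
\[
J_0(V):=\int\eps\big(|DV|^2+\langle Y\rangle^2V^2\big)\le C\|F_1\|^2+C\lambda^2\|Y_NF_2\|^2 .
\]
\end{lemma}

\begin{proof}
The operator $\mathcal H=-\dv_kD+|Y|^2$ with form domain $\mathcal V$ has a basis of Hermite--Laguerre eigenfunctions. These are products of $e^{-|Y|^2/2}$ with polynomials even in $Y_N$. First let $V$ be a finite combination of them, with coefficients in $C_c^\infty(s_0,\infty)$. Integration by parts gives
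\begin{align*}
2\langle\mathcal AV,\mathcal SV\rangle=\int\Big[&(h''-W_s-Z\cdot DW)V^2-(G_s+Z\cdot DG)DV\cdot DV\\
&+2G^{ij}\,\partial_iV\,\partial_jZ^l\,\partial_lV+V\,GDV\cdot D\dv Z\Big].
\end{align*}
The bounds on $G$ imply
\[
|G_s|+|Z\cdot DG|+|DZ|\le C\eps|Y|,\qquad|D^2Z|\le C\eps,\qquad|W_s|+|Z\cdot DW|\le C\eps|Y|^3 .
\]
With $J=\int\eps\langle Y\rangle(|DV|^2+\langle Y\rangle^2V^2)$, we deduce
\[
\|\mathcal TV\|^2\ge\|\mathcal SV\|^2+K_0\lambda^{3/2}\int\eps V^2-C_1J .
\]
Now test $\mathcal SV$ with $\eps\langle Y\rangle V$. We use $W\ge|Y|^2/2$, $h'+N+k\le2\lambda$, and $\lambda\langle Y\rangle\le\eta\langle Y\rangle^3+C_\eta\lambda^{3/2}$ with $\eta$ small. We also use $\|\eps\langle Y\rangle V\|^2\le\eps_0J$. This yields
\[
J\le C_2\lambda^{3/2}\int\eps V^2+C_2\eps_0\|\mathcal SV\|^2 .
\]
For $K_0=(C_1+1)C_2$ and $\eps_0\le1/K_0$, we conclude that
\begin{equation}\label{carl0}
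J_0(V)\le J\le\|\mathcal TV\|^2 .
\end{equation}
By density, $J_0(V)\le\|\mathcal TV\|^2$ on the space $\mathcal W$ of functions with $V_s,\mathcal HV\in L^2$ and $V(s_0)=0$.

We claim that every $V\in L^2(s_0,\infty;\mathcal V)$ with $V(s_0)=0$ and $\mathcal TV\in L^2$ belongs to $\mathcal W$. Write $\mathcal T+h'+N+k=\partial_s+\mathcal H+\mathcal E$. The operator $\mathcal E$ contains only tangential derivatives. By the usual estimates for the Hermite operator in the tangential variables, $\mathcal E$ has norm at most $C(r_0+\eps_0)$ from $\mathcal V$ to $\mathcal V'$ and from the domain of $\mathcal H$ to $L^2$. So the Neumann series for $(\partial_s+\mathcal H+\mathcal E)^{-1}$ converges in both settings. Since $h'$ is bounded, the claim follows.

In the general case, Hardy's inequality gives $\|F_2\|_{L^2\mathcal V'}\le C\|Y_NF_2\|$. Let $V_2$ be the energy solution of $(\mathcal T+2\lambda)V_2=F_2$ with $V_2(s_0)=0$. This problem is coercive uniformly in $\lambda$, so $\|V_2\|_{L^2\mathcal V}\le C\|Y_NF_2\|$. Since $\mathcal T(V-V_2)=F_1+2\lambda V_2$, it remains to apply \eqref{carl0} to $V-V_2$.
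\end{proof}

\subsection{The unique continuation argument}

\begin{lemma}\label{lem:decay}
Assume alternative (b) of Theorem \ref{th:dich}. For every $M_0\ge1$ there is $\theta>0$ such that, for all small $r$,
\[
|z(x,T)|\le C\exp(-r^{-M_0})\quad\text{for }|x|\le\theta r .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the setting.} We have $Lz=(b-b_0)\cdot\nabla z$ and $|b-b_0|\le Cy^{-\alpha}|Dw|$. Lemma \ref{lem:int} gives $y|Dw|\le C_M\min\{\rho^M,y^\alpha\}$ and $|z|=|w_t|\le C_M\min\{1,\rho^My^{-2}\}$ for every $M$. We combine the latter bound with Lemma \ref{lem:loc}(i) and the interior gradient estimate. Thus, for every $M$,
\begin{equation}\label{flat}
|b-b_0|\le C_M\rho^My^{-1-\sigma},\qquad|z|+y|Dz|\le C_M\rho^M .
\end{equation}

Let $r$ be small, and set
\[
\lambda=r^{-2M_0},\qquad\eps_1=r/\sqrt\lambda,\qquad\chi=\vartheta(|x|/2r)\,\vartheta(\eps/2\eps_1),\qquad V=\Theta\chi z .
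\]
Let $\mathcal D=\{|x|<3r,\ \eps<3\eps_1\}$ and $I=\int_{\mathcal D}\eps\Theta^2z^2$. By \eqref{flat}, $V\in L^2(s_0,\infty;\mathcal V)$ and $I<\infty$. In $\mathcal D$ we have $0\le h'\le\lambda$ and
\begin{equation}\label{weight}
1\le\Theta\,(\eps/\eps_1)^{\lambda/2}e^{|Y|^2/2}\le e^\lambda .
\end{equation}
Where $\chi\ne1$, either $\eps\ge\eps_1$ or $|Y|^2\ge\lambda(\eps_1/\eps)^2/4$. So $\Theta\le C^\lambda\eps^{N+4}$ on this part of $\mathcal D$. Also $Y_N^k\,dY\,ds=c\,\eps^{-N-k-2}y^k\,dx\,dt$. Therefore
\begin{equation}\label{IJ}
I\le J_0(V)+C^\lambda .
\end{equation}
By \eqref{L}, $\mathcal TV=F_1+F_2$, where
\[
F_1=4\eps^2\Theta\big(B\cdot D(\chi z)+[L,\chi]z\big),\qquad F_2=4\eps^2\Theta\chi\,(b-b_0)\cdot\nabla z .
\]
The commutator is supported where $\chi\ne1$, and $y^{k-2}$ is integrable near $y=0$. Hence
\begin{equation}\label{F1}
\|F_1\|^2\le C\eps_1J_0(V)+C^\lambda .
\end{equation}

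\emph{Step 2: a pointwise bound.} We claim that, on the support of $\chi$,
\begin{equation}\label{point}
\Theta\,(|z|+y|Dz|)\le\lambda^C\langle Y\rangle^{-N-3}\eps^{-1/2}(1+I)^{1/2}.
\end{equation}
Suppose first that $|Y|\le\lambda^3$, and let $\ell=\eps\lambda^{-3}$. Then $Q_{2\ell}(X)\subset\mathcal D$, and $\Theta$ varies there by a bounded factor. The claim follows from Lemma \ref{lem:loc}(i) and the interior gradient estimate at scale $\min\{y/2,\ell\}$.

For larger $|Y|$, fix a small $r_1$ independent of $r$, and consider
\[
\Xi=\sup_{0<\ell\le r_1}\ \ell^{1/2}(\eps_1/\ell)^{\lambda/2}\sup_{Q_\ell}|z| .
\]
It is finite by \eqref{flat}. The scales $\ell\ge r/(2\lambda^2)$ contribute at most $C\lambda^\lambda$. For smaller $\ell$, apply Lemma \ref{lem:loc}(ii) with $t_0=T-\ell^2$ and $K=\lambda^2$. At time $t_0$, the points involved satisfy $|x|\le r$ and $|Y|\le\lambda^2$, so \eqref{point} is available there. Using \eqref{weight}, we obtain
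\[
\Xi\le C\lambda^\lambda+\lambda^Ce^{\lambda^4/2}(1+I)^{1/2}+Ce^{-\lambda^2}(2\lambda^2)^{\lambda/2}\,\Xi .
\]
Hence $\Xi\le e^{\lambda^4}(1+I)^{1/2}$. If $|Y|\ge\lambda^3$, then $\eps\le\rho\le3\eps|Y|$, and
\[
\Theta\,(|z|+y|Dz|)\le C\Theta\sup_{Q_{2\rho}}|z|\le Ce^\lambda(6|Y|)^{\lambda/2}e^{-|Y|^2/2}\eps^{-1/2}\,\Xi\le e^{-|Y|^2/4}\eps^{-1/2}(1+I)^{1/2}.
\]
This proves \eqref{point}.

\emph{Step 3: absorption.} On the support of $\chi$ we have $\rho^M\le C_Mr^{M-2}\eps^2\langle Y\rangle^2$. By \eqref{flat} and \eqref{point},
\[
|Y_NF_2|\le C_M\lambda^Cr^{M-2}\,\eps\,\langle Y\rangle^{-N-1}Y_N^{-1-\sigma}(1+I)^{1/2}.
\]
The right-hand side is square integrable, because $2\sigma<k-1$. Since $\lambda$ is a fixed power of $1/r$, we can choose $M$ so that $\lambda^2\|Y_NF_2\|^2\le r(1+I)$ for small $r$. Lemma \ref{lem:carl}, \eqref{IJ} and \eqref{F1} now give $I\le C^\lambda$.

Take $\eps=\theta\eps_1$ and $|x|\le2\theta r$, so that $|Y|^2\le\lambda$. By \eqref{point} and \eqref{weight}, $|z|\le C^\lambda\theta^{(\lambda-1)/2}\le e^{-\lambda}$ there, for a small fixed $\theta$. Finally, apply Lemma \ref{lem:loc}(ii) with $\ell=\theta\eps_1$, $t_0=T-\ell^2$ and $K=\sqrt\lambda=r^{-M_0}$.
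\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
We must exclude alternative (b). We use the two-sphere one-cylinder inequality \cite{EFV}. It states that a bounded strong solution of $|v_t-\Delta v|\le C_0|\nabla v|$ in $B_4\times(-16,0]$ satisfies
\[
\|v(\cdot,0)\|_{L^2(B_1)}\le C\|v(\cdot,0)\|_{L^2(B_{1/4})}^{\theta_0}\|v\|_\infty^{1-\theta_0},
\]
where $C$ and $\theta_0\in(0,1)$ depend only on $N$ and $C_0$.

Assume (b). Let $e(s)$ be the quadratic mean of $z(\cdot,T)$ over the Euclidean ball $B_{s/32}(x_0+s\nu(x_0))$. Since $|b|\le C/y$, the inequality at scale $s/8$ gives $e(17s/16)\le Ce(s)^{\theta_0}$ for small $s$. Fix a small $s_*$ and put $s_j=(16/17)^js_*$. Then $e(s_*)\le Ce(s_j)^{\theta_0^j}$. By Lemma \ref{lem:decay}, $e(s_j)\le C\exp(-cs_j^{-M_0})$. Choose $M_0$ with $(17/16)^{M_0}\theta_0>1$ and let $j\to\infty$. We get $e(s_*)=0$.

The same inequality along chains of balls gives $z(\cdot,T)\equiv0$ in $\Omega$. Thus $u(\cdot,T)\in C^2(\Omega)\cap C(\overline\Omega)$ solves $-\Delta u=|\nabla u|^p$ with zero boundary values. By the strong maximum principle it vanishes identically. This contradicts Theorem A(iii).
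\end{proof}

\section{Solutions with prescribed singularities}\label{s5}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Set $\gamma=\beta\kappa/40$ and $\eta=\min\{1,\gamma\}$. Choose $E\in(\kappa+2\gamma,\kappa+3\gamma)$ not an integer, and write $\varpi=\rho^E(\rho/y)^\sigma$. Since $\kappa\ge2$,
\begin{equation}\label{exps}
\kappa'<\kappa+\gamma,\qquad\rho^{\kappa(1+\beta/4)}y^{-\sigma}\le\rho^\gamma\varpi,\qquad\kappa/\alpha-\beta\ge\kappa+20\gamma .
\end{equation}
We first choose $r$ small, and then $T\le r^2$ small depending on $r$. The constants $C$ depend on neither.

\emph{Step 1: an approximate solution.} There is a polynomial $\Pi=O(\rho^\kappa)$ such that $\Pi-g$ is divisible by $y^2$ and $L\Pi=O(\rho^{2\kappa})$. Indeed,
\[
L_0\big(y^{i+2}\varphi(\xi,\tau)\big)=-(i+2)(i+1+k)y^i\varphi+y^{i+2}L_0\varphi .
\]
So $\varphi\mapsto L_0(y^2\varphi)$ is a bijection of the homogeneous polynomials in $(\xi,y,\tau)$ of each degree. Starting from $g$, we remove the Taylor terms of $L\Pi$ one degree at a time. Define
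\[
a=A(g+y^\kappa),\qquad\Lambda=U(d+a)-U(d),\qquad\bar u=\vartheta(|x|/8r)\,\big(U(d)+\Lambda-\Pi\big),
\]
and extend $\bar u$ by zero to $\Omega$.

Let $\ell=\rho^{1+\gamma}$. Since $c\rho^{\kappa'}\le g+y^\kappa\le C\rho^\kappa$, we have $|D^ja|\le Ca\ell^{-j}$, $|a_t|\le Ca\ell^{-2}$ and $a\le C\rho^{\kappa/\alpha}$. Hence $\rho^{j-1}|D^ja|+\rho|a_t|\le C\rho^\gamma$ for $1\le j\le3$. For $|x|\le4r$, it follows that
\begin{gather}
|D^j\bar u|\le C(y+a)^{\alpha-j}\quad(1\le j\le3),\qquad\nabla\bar u=U'(y+A(g))(\nu(x_0)+o(1))\ \text{ as }\rho\to0,\label{ubar}\\
y^j|D^j\Lambda|\le C\min\{\rho^\kappa,\rho^\gamma\varpi\}\quad(0\le j\le3).\label{Lam}
\end{gather}
To check \eqref{Lam}, write $\Lambda=a\int_0^1U'(d+sa)\,ds$, so that $|D^j\Lambda|\le C\Lambda\min\{y,\ell\}^{-j}$. For $y\le\ell$, use \eqref{tail} and \eqref{exps}. For $y\ge\ell$, the left-hand side is at most $Ca\ell^{-\beta}\rho^{-3\gamma}\le C\rho^{\kappa+16\gamma}$.

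\emph{Step 2: the initial data.} Let $\mathcal B$ be the set of caloric polynomials $R$ of degree less than $E$ with $|R|\le r^{\eta/2}\rho^E$ on $\{t=0\}$. This is a compact convex set of finite dimension. By scaling and equivalence of norms, $|D^jR|\le C\rho^{E-j}$ at $t=0$, and the coefficients of $R$ of degree $i$ are $O(T^{(E-i)/2})$.

Let $\Lambda_R(x)$ be defined as $\Lambda(x,0)$, with $g$ replaced by $g+R|_{y=0}$. Let $u$ be the solution with initial value
\[
u_0=\vartheta(|x|/8r)\,\big(U(d)+\Lambda_R-\Pi-R\big)\big|_{t=0}.
\]
Since $E>\kappa'$, the upper bounds in \eqref{ubar} and \eqref{Lam} hold for $u_0$ and $\Lambda_R$. The last factor vanishes at $y=0$ and increases with $y$. So $u_0$ is smooth, nonnegative, and zero on $\partial\Omega$. By \eqref{Phimu}, $|u_0-\bar u(\cdot,0)|\le2r^{\eta/2}\rho^E$.

For $0\le t<T$ let
\[
\mathcal M(t)=\max\Big\{\sup_{\Omega\times[0,t]}\frac{|\nabla(u-\bar u)|}{1+|\nabla\bar u|},\ \sup_{\{|x|\le4r\}\times[0,t]}\frac{|u-\bar u|}{\min\{\rho^\kappa,\varpi\}}\Big\},
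\]
with $\mathcal M=\infty$ once the classical solution has ceased to exist. The function $\mathcal M$ is nondecreasing. It tends to $\infty$ if blow-up occurs before $T$. By continuous dependence on the data, $\min\{\mathcal M,2\}$ is continuous in $(t,R)$.

We record two facts, valid at $t=0$ and as long as $\mathcal M\le1$. First,
\begin{equation}\label{far}
\|(u-\bar u)(\cdot,t)\|_{C^1(\Omega\setminus\{|x|<r/4\})}\to0\quad\text{as }T\to0,\text{ uniformly in $t$ and $R$.}
\end{equation}
Indeed, outside $\{|x|<r/8\}$, both $\nabla u$ and the $C^2$ norm of $u_0$ are bounded in terms of $r$. Local parabolic $L^q$ estimates make $u$ and $\nabla u$ uniformly H\"older continuous in time, and the coefficients of $R$ tend to zero.

Second, with $\delta=(\kappa+\gamma-\kappa')/3>0$,
\begin{equation}\label{interp}
|u-\bar u|\le C\rho^{\kappa+\gamma}\ \text{ for }|x|\le\tfrac r2\quad\Longrightarrow\quad|\nabla(u-\bar u)|\le C\rho^\delta(y+a)^{-\beta}\ \text{ for }|x|\le\tfrac r4 .
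\end{equation}
To see this, rescale a cylinder of radius $(y+a)/8$ to unit size, and divide by $(y+a)^\alpha$. On this cylinder $y+a$ varies by a bounded factor, so the rescaled gradient is bounded. The $L^q$ estimates up to the parabolic boundary bound the rescaled $u-\bar u$ in $C^{1,1/2}$ in space. Its supremum is at most $C\rho^{3\delta}$, because $a^\alpha\ge c\rho^{\kappa'}$. Interpolation gives \eqref{interp}.

In particular, $\mathcal M(0)\le1/4$.

\emph{Step 3: the choice of $R$.} Let $v=w-\Pi$. For $|x|\le4r$ we have $v=\bar u-u-\Lambda$ and $v(\cdot,0)=R-\Lambda_R$. Assume $\mathcal M(t)\le1$. Then $|u|+y|\nabla u|\le Cy^\alpha$ there.

We argue as in Lemma \ref{lem:int}, including the initial time when the cylinder meets it. The function $v$ solves a linear equation with source $\mathcal F[U(d)-\Pi]$. After rescaling, this source has H\"older norm at most $C\rho^{2\kappa-\alpha}\le C\rho^E$. The initial values are controlled in $C^3$ by \eqref{ubar} and \eqref{Lam}. For $|x|\le2r$, Schauder estimates therefore give
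\[
|v|+y|Dv|+y^2|D^2v|\le C\min\{\rho^\kappa,\varpi\}.
\]
Thus $y|Dw|\le C\min\{\rho^\kappa,y^\alpha\}$. As in Lemma \ref{lem:int}, and by \eqref{exps}, we get $y^2|Lw|\le C\rho^\gamma\varpi$. With \eqref{LL0}, this yields $y^2|L_0v|\le Cr^\eta\varpi$.

The function
\[
\tilde v=\vartheta(|x|/2r)\,\big(v-R+\vartheta(t/y^2)\Lambda_R\big)
\]
vanishes at $t=0$. Extend it by zero to $t<0$, and put $f=L_0\tilde v$. Then
\begin{equation}\label{source}
y^2|f|\le Cr^\eta\varpi\quad\text{as long as }\mathcal M\le1 .
\end{equation}
Here the terms containing $\Lambda_R$ are bounded by \eqref{Lam}, since $\rho(x,t)$ and $\rho(x,0)$ are comparable for $t\le y^2$. The derivatives of $\vartheta(|x|/2r)$ are supported in $\{r\le|x|\le2r\}$. There we use \eqref{Lam}, \eqref{far} and the smallness of $R$.

Define $f^*=\vartheta(\mathcal M(t))f$ when $t>0$ and $\mathcal M(t)\le1$, and $f^*=0$ otherwise. At each point, $f^*$ depends continuously on $R$. By Lemma \ref{lem:lin}(iii), so does $\Pi_{f^*}$, and
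\begin{equation}\label{duh}
|\mathcal Kf^*-\Pi_{f^*}|\le Cr^\eta\varpi .
\end{equation}
At $t=0$ we have $\mathcal Kf^*=0$. Equivalence of norms for polynomials then gives $|\Pi_{f^*}|\le Cr^\eta\rho^E$ on $\{t=0\}$. For small $r$, the map $R\mapsto-\Pi_{f^*}$ thus sends $\mathcal B$ into itself. We fix a Brouwer fixed point $R$.

\emph{Step 4: the solution stays close to $\bar u$.} Consider the times at which $\mathcal M\le1/2$. For these times $f^*=f$, so $\tilde v=\mathcal Kf^*$ by Lemma \ref{lem:lin}(i). Since $R=-\Pi_{f^*}$, \eqref{duh} and \eqref{Lam} give
\begin{equation}\label{close}
|w-\Pi|+|u-\bar u|\le Cr^\eta\varpi\quad\text{for }|x|\le r .
\end{equation}
At a boundary point $X_1$ with $|x_1|\le r/2$, apply Lemma \ref{lem:layer} with the parameters \eqref{param}. On $\{d=H\}$, condition \eqref{top} follows from \eqref{close}, as in Section \ref{s3}. On $\{t=0\}$, write $\tilde g=g+y^\kappa+R|_{y=0}$. In the region of the lemma,
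\[
|\tilde g-\mu|\le\omega,\qquad|u_0-\Phi(d,\tilde g)|=|\tilde g-\Pi-R|\le C\rho_1^{\kappa-1}y\le\omega d/H .
\]
So \eqref{top} holds there too.

The lemma gives $|u-\Phi(d,\mu)|\le6\omega$ above $X_1$ for $d<H$. At the same points, $|\bar u-\Phi(d,\mu)|\le2\omega$ by the last computation with $R=0$. For $d\ge H$ we use \eqref{close}. Altogether,
\[
|u-\bar u|\le C\rho^{\kappa+\gamma}\quad\text{for }|x|\le r/2 .
\]
Together with \eqref{close}, \eqref{interp} and \eqref{far}, this gives $\mathcal M\le1/4$, once $r$ and then $T$ are small.

By continuity, $\mathcal M\le1/4$ on $[0,T)$. Hence $u$ is classical on $[0,T)$, and its gradient is bounded away from $(x_0,T)$. Finally, \eqref{interp} and \eqref{ubar} give \eqref{prescribed}. Since $g(0,0)=0$, the gradient blows up at $(x_0,T)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:exist}]
For a positive $P$, take $g=P$ and $\kappa=\kappa'=2n$. For a nonnegative $P$, take $g=P+(|\xi|^2+\tau)^{n+1}$, $\kappa=2n$ and $\kappa'=2n+2$, which is admissible when $n>40(p-1)$. In both cases $m=P+o(\rho^{2n})$. This proves (i). For (ii), take $g=(|\xi|^2+\tau)^n/(p-2)$ and let $t\to T$ in \eqref{prescribed}.

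For (iii), choose integers $i\ge j\ge1$ with $2i/j\in q_0+\mathbb Z$. Put $q_1=2i+2i/j$ and
\[
g_0=(\xi_1^j-\tau^i)^2+\xi_1^2\tau^{2i}+\sum_{l=2}^{N-1}\xi_l^2,\qquad g=\frac{(|\xi|^2+\tau)^n}{p-2}\,g_0 .
\]
If $\tau^i/2\le\xi_1^j\le2\tau^i$, the second term of $g_0$ is at least $c\tau^{q_1}$. Otherwise the first term is at least $c(\xi_1^{2j}+\tau^{2i})$. Hence $g_0\ge c(|\xi|^2+\tau)^{q_1}$ near the origin. So Theorem \ref{th:exist} applies with $\kappa=2n$ and $\kappa'=2n+2q_1$ whenever $n>40(p-1)q_1$.

At $\xi=\tau^{i/j}e_1$ we have $g_0=\tau^{q_1}$ and $(p-2)g\sim\tau^{n+q_1}$. On the other hand, $g_0\le2\tau^{q_1}$ forces $\xi_1^j\sim\tau^i$, and then $g_0\ge(1-o(1))\tau^{q_1}$. Therefore $(p-2)\min_\xi g\sim\tau^{n+q_1}$. By \eqref{prescribed},
\[
\|\nabla u(t)\|_\infty\sim\big((p-2)\min_\xi g\big)^{-1/(p-2)}\sim(T-t)^{-(n+q_1)/(p-2)} .
\]
This is the assertion with $q=n+q_1$.
\end{proof}

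\end{document}
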